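\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\scal}[2]{\langle{#1},{#2}\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title{Isodiametric sets in rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isodiametric problem in the complex, quaternionic and octonionic hyperbolic spaces: among compact sets with a given diameter, geodesic balls are the only ones of maximal volume. The same holds in the corresponding projective spaces for diameters less than $\arctan(1/\sqrt2)$. More generally, we show that the largest distance between a point of one set and a point of another is at least the sum of the radii of the balls having the same volumes. No symmetry or regularity is assumed. We deduce that balls are isodiametric in all products of hyperbolic spaces, and a sharp conformal isodiametric inequality in the Heisenberg group.
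\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bieberbach~\cite{bieberbach} and Urysohn~\cite{urysohn}, no subset of $\R^n$ has larger volume than a ball with the same diameter. Schmidt~\cite{schmidt} extended this to the sphere and to the real hyperbolic space, and a modern proof was given by B\"or\"oczky and Sagmeister~\cite{bs}. Here we study the question in the hyperbolic and projective spaces over the complex numbers, the quaternions and the octonions. A compact set is called \textit{isodiametric} if its volume is maximal among sets with the same diameter.
\smallskip

The proofs in constant curvature use symmetrizations with respect to totally geodesic hypersurfaces, and the spaces considered here have no such hypersurfaces. The Heisenberg group, which acts simply transitively on the horospheres of the complex hyperbolic space, shows that the answer may change when these symmetries are lost. Rigot~\cite{rigot} proved that its Carnot-Carath\'eodory balls are not isodiametric. Leonardi, Rigot and Vittone~\cite{lrv} solved the problem there among rotationally invariant sets, for which a Steiner symmetrization is available, and found that the solutions are not unique.
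\smallskip

Our main result is that balls are the only isodiametric sets in every rank one symmetric space $X$ of noncompact type. Let $|F|$ denote the volume of $F\subset X$, and let $\rho(F)$ be the radius of a ball with volume $|F|$. We prove that for all nonempty compact sets $F$, $F'\subset X$,
\begin{equation}\label{e:main}
 \rho(F)+\rho(F')\leq \max\{d(x,y)~;~x\in F,\ y\in F'\}~.
\end{equation}
For sets of positive volume, equality holds only for concentric balls. Taking $F'=F$ gives the isodiametric inequality $2\rho(F)\leq\diam F$ together with its equality case. The same statements hold in the projective spaces, normalized to have diameter $\pi/2$, as long as the right-hand side of \eqref{e:main} is less than $\arctan(1/\sqrt2)$. See Theorem~\ref{thm:main}.
\smallskip

In constant curvature, \eqref{e:main} is known as a Blaschke-Santal\'o type inequality for intersections of congruent balls, see Gao, Hug and Schneider~\cite{ghs} and Bezdek~\cite{bezdek}. We know of no earlier solution of the isodiametric problem in an irreducible symmetric space of nonconstant curvature. A solution of the \textit{isoperimetric} problem in the noncompact rank one spaces has recently been announced by Kalaj~\cite{kalaj}. We do not use it, and we know no way to derive \eqref{e:main} from it.
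\smallskip

Let us describe the proof. We maximize $|A|^\alpha|A'|^{1-\alpha}$ among pairs of sets whose points are at mutual distance at most $D$. For a maximizing pair, the map which sends a point of $\p A$ to the opposite point of $\p A'$ has constant Jacobian in a weak sense. This is an equation of Monge-Amp\`ere type, see Propositions~\ref{prop:inner} and~\ref{prop:outer}. We then consider the largest $a_*$ such that $A$ is a union of balls of radius $a_*$. If $A$ is not a ball, its inner parallel sets at distance slightly more than $a_*$ have edges. Rounding off these edges produces a strict subsolution, which can be made to touch $A$ from outside, and this is impossible.

The scheme is a weak form of Hilbert's argument at an extremal principal curvature~\cite{hilbert}, and is close in spirit to the convex envelope method of Alvarez, Lasry and Lions~\cite{all}. The difficulty specific to our spaces is that geodesic spheres are not umbilic, so that the equation depends on the normal direction. The key point is that the equation is jointly convex in the normal vector and the second fundamental form, see Lemma~\ref{lem:convex}. No regularity theory is needed.
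\smallskip

Inequality \eqref{e:main} provides a symmetrization which does not increase diameters. It follows that balls are isodiametric in all products of noncompact rank one spaces and Euclidean spaces, see Corollary~\ref{cor:products}. Letting the diameter tend to infinity in the complex hyperbolic space, we also come back to the Heisenberg group and get a sharp isodiametric inequality for conformal changes of the Kor\'anyi distance, see Corollary~\ref{cor:heis}. We do not treat large diameters in the projective spaces, nor irreducible spaces of higher rank.
\smallskip

Section~\ref{sec:prelim} contains the geometric background and two convexity lemmas. In Section~\ref{sec:pb} we introduce extremal pairs and derive the necessary conditions they satisfy. In Section~\ref{sec:balls} we show that they are pairs of balls and draw the consequences.

\section{Notations and preliminary results}\label{sec:prelim}

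\subsection{Rank one symmetric spaces}
Throughout, $X$ is either a hyperbolic space $\K H^n$ with $\K\in\{\R,\C,\mathbb H,\mathbb O\}$, or a projective space $\K P^n$ with $\K\in\{\C,\mathbb H,\mathbb O\}$. Here $n\geq2$, and $n=2$ if $\K=\mathbb O$. The metric is normalized so that the least absolute value of the sectional curvature is $1$. We set
\begin{align*}
 &\epsilon=-1, && \sn=\sinh, && \cs=\cosh, && D_0=+\infty &&\text{in the hyperbolic case},\\
 &\epsilon=1, && \sn=\sin, && \cs=\cos, && D_0=\arctan(1/\sqrt2) &&\text{in the projective case},
\end{align*}
and we fix $D\in(0,D_0)$. The closed ball with center $z$ and radius $t$ is $\overline B(z,t)$, its volume is $v(t)$, and $N_t(F)=\{x~;~\dist(x,F)\leq t\}$.

We refer to \cite[Chapter 3]{besse} and \cite[\S19]{mostow} for the following facts. In the projective case, geodesics of length less than $\pi/2$ are the unique minimizers between their endpoints. Balls of radius less than $\pi/4$ are strictly convex, and the distance from the center is convex on them. Note that $D_0<\pi/4$. In the hyperbolic case the same holds with no restriction on lengths and radii.

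The curvature tensor is parallel, and for $\xi\in T_zX$,
\[
 R(\cdot,\xi)\xi=\epsilon\,\big(|\xi|^2I-\xi\otimes\xi+3\,\Pi(\xi)\big)~.
\]
Here $\Pi(\xi)$ depends quadratically on $\xi$. When $|\xi|=1$, it is the orthogonal projection onto a subspace of $\xi^\perp$ of dimension $\dim_\R\K-1$. For unit vectors $\xi$, $\zeta$, the distance $d$ between $\exp_z(t\xi)$ and $\exp_z(s\zeta)$ is given by the law of cosines
\begin{equation}\label{e:cos}
 \cs^2 d=\big(\cs t\,\cs s+\epsilon\sn t\,\sn s\,\scal{\xi}{\zeta}\big)^2+\sn^2t\,\sn^2s\,\scal{\Pi(\zeta)\xi}{\xi}~.
\end{equation}
For $\K=\R,\C$ this is read off the usual projective models. The other cases follow because any two vectors at $z$ are tangent to a totally geodesic copy of $\C H^2$, resp.\ $\C P^2$.

\subsection{Spheres and parallel hypersurfaces}
We identify tangent spaces along a geodesic by parallel transport. Unless otherwise stated, operators attached to a unit vector $\xi$ act on $\xi^\perp$. The shape operator of a hypersurface with unit normal $\nu$ is $\nabla\nu$.

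The normal Jacobi fields along $\exp_z(t\xi)$ that vanish at $t=0$ are given by $S_t=\sn t\,(I-\Pi(\xi))+\sn t\cs t\ \Pi(\xi)$. We set $\sigma(t)=\det S_t$, so that $v'$ is a constant multiple of $\sigma$. The sphere of radius $t$ has shape operator $H_t=S_t'S_t^{-1}$, which we write as
\begin{equation}\label{e:H}
 H_t(\xi)=p(t)\,I+q(t)\,P(\xi)~,
\end{equation}
where
\begin{align*}
 &p=\coth, && q=\tanh, && P(\xi)=\Pi(\xi) &&\text{in the hyperbolic case},\\
 &p=\cot-\tan, && q=\tan, && P(\xi)=|\xi|^2I-\Pi(\xi) &&\text{in the projective case}.
\end{align*}
In both cases $P$ is quadratic in $\xi$, and
\begin{equation}\label{e:pq}
 0\leq P(\xi)\leq|\xi|^2I~,\qquad p(t)-q(t)\geq\omega:=p(D)-q(D)>0\quad\text{for }0<t\leq D~.
\end{equation}
The positivity of $\omega$ is the reason for our choice of $D_0$. On $(0,D]$, the operator $H_t$ is positive and decreasing in $t$. Since $\sigma'/\sigma=\tr H_t$, the function $\sigma$ is strictly increasing and log-concave there. Hence $v$ is log-concave as well.

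Given a hypersurface $\Sigma$ with unit normal $\nu$, we denote by $J_\Sigma(x)$ the absolute value of the Jacobian at $x$ of the map $x'\in\Sigma\mapsto\exp_{x'}(-D\nu(x'))$.

\begin{lem}\label{lem:parallel}
Let $a,b>0$ with $a+b=D$. Let $\Sigma_0$ be a hypersurface with unit normal $\xi$ and shape operator $L\geq H_b$ at $z$. Flowing a neighbourhood of $z$ in $\Sigma_0$ for time $a$ along the normals gives a smooth hypersurface $\Sigma$ through $x=\exp_z(a\xi)$, and
\[
 J_\Sigma(x)=\frac{\sigma(b)\det(L-H_b)}{\sigma(a)\det(L+H_a)}~.
\]
If $L>H_b$, the shape operator of $\Sigma$ at $x$ is $>H_D$.
\end{lem}

\begin{proof}
The differentials of the normal flows for times $a$ and $-b$ are $S_a(H_a+L)$ and $S_b(H_b-L)$. The first one is invertible, and the formula follows. Differentiating $S_t'+S_tL$ and using $(S_t')^2-S_tS_t''=I$, one finds that the shape operator of $\Sigma$ is $H_a-S_a^{-1}(L+H_a)^{-1}S_a^{-1}$. This is strictly increasing in $L$, and it equals $H_D$ when $L=H_b$, as one sees by taking a sphere for $\Sigma_0$.
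\end{proof}

\subsection{Two convexity properties}
The first property is the analogue for balls of Loeper's maximum principle in optimal transport~\cite{loeper}.

\begin{lem}\label{lem:cone}
Let $\xi_1,\dots,\xi_l$ and $\xi=\sum\lambda_i\xi_i$ be unit vectors in $T_zX$, with $\lambda_i\geq0$. Any closed ball of radius $D$ that contains all the points $\exp_z(D\xi_i)$ contains $\exp_z(D\xi)$.
\end{lem}

\begin{proof}
Let $w=\exp_z(s\zeta)$ be the center, with $|\zeta|=1$. We may assume $0<s\leq2D$. Set $\Phi(e)=\scal{e}{\zeta}^2+\scal{\Pi(\zeta)e}{e}$. Let $Q(e)=\Phi(e)$ in the hyperbolic case and $Q(e)=|e|^2-\Phi(e)$ in the projective case. Then $Q$ is a quadratic form with $0\leq Q(e)\leq|e|^2$. Expanding \eqref{e:cos}, we see that for a unit vector $e$,
\[
 d(w,\exp_z(De))\leq D\iff p(D)+q(D)Q(e)\leq\ell(e):=2\,\frac{\cs s}{\sn s}\,\scal{e}{\zeta}~.
\]
Set $\Lambda=\sum\lambda_i\geq1$. By convexity of $Q$ and since $p(D)>q(D)$,
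\[
 \ell(\xi)=\sum\lambda_i\ell(\xi_i)\geq\Lambda p(D)+q(D)\,Q(\xi)/\Lambda\geq p(D)+q(D)Q(\xi)~. \qedhere
\]
\end{proof}

For positive definite quadratic forms $Y$ and $G$ we set
\[
 \Psi(Y,G)=\log\det(Y+G)-\log\det Y=\sum_j\log(1+\mu_j)~,
\]
where the $\mu_j>0$ are the eigenvalues of $G$ relative to $Y$. Thus $\Psi$ is positive, decreasing in $Y$, increasing in $G$, and unchanged when both forms are multiplied by the same positive number. By the min-max principle, it does not increase when both forms are restricted to a subspace.

In the next lemma we use \eqref{e:H} to define $H_t(\xi)$ on the whole of $T_zX$, for every $\xi$ with $|\xi|\leq1$.

\begin{lem}\label{lem:convex}
Let $a,b\in(0,D]$ and $c\in\R$. The set of pairs $(\xi,M)$, with $\xi\in T_zX$ and $M$ a symmetric operator on $T_zX$, such that
\[
 |\xi|\leq1,\qquad M>H_b(\xi),\qquad\Psi\big(M-H_b(\xi),\,H_a(\xi)+H_b(\xi)\big)\leq c
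\]
is closed and convex.
\end{lem}

\begin{proof}
Set $Y=M-H_b(\xi)$ and $Z=M+H_a(\xi)$. The first two conditions define a convex set, because $\scal{P(\xi)e}{e}$ is convex in $\xi$ for every $e$. The function $\Psi=\log\det Z-\log\det Y$ tends to $+\infty$ when $Y$ degenerates, which gives closedness. It remains to show that $\Psi''\geq0$, where primes denote derivatives at $t=0$ along a line $(\xi+t\dot\xi,M+t\dot M)$.

We regard all operators as quadratic forms and write $P(\xi+t\dot\xi)=P_0+tP_1+t^2P_2$. This form is nonnegative for all real $t$. Hence $P_2\geq0$ and
\begin{equation}\label{e:discr}
 \tau P_1(e,e)\leq\tau^2P_0(e,e)+P_2(e,e)\qquad\text{for all }\tau\in\R,\ e\in T_zX~.
\end{equation}
Set $\beta=q(a)+q(b)$. Using \eqref{e:pq} we have
\begin{equation}\label{e:ZY}
 Z'=Y'+\beta P_1~,\qquad Z-Y=(p(a)+p(b))I+\beta P_0\geq2\beta P_0~.
\end{equation}
Moreover $Z''=2q(a)P_2$, $Y''=-2q(b)P_2$ and $Y^{-1}\geq Z^{-1}$. Therefore
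\begin{equation}\label{e:second}
 \Psi''\geq2\beta\tr(Z^{-1}P_2)+\tr\big((Y^{-1}Y')^2\big)-\tr\big((Z^{-1}Z')^2\big)~.
\end{equation}
The right-hand side does not depend on the basis. We choose a basis $(e_i)$ in which $Z$ is the identity matrix and $Z'$ is diagonal, with entries $\tau_i$. Then
\[
 \sum\tau_i^2=\tr(Z'Y')+\beta\sum\tau_iP_1(e_i,e_i)~.
\]
The Cauchy-Schwarz inequality for the matrices $Y^{1/2}Z'Y^{1/2}$ and $Y^{-1/2}Y'Y^{-1/2}$, together with $Y\leq Z$, gives
\[
 2\tr(Z'Y')\leq\tr(Z'YZ'Y)+\tr\big((Y^{-1}Y')^2\big)\leq\sum\tau_i^2\,Y(e_i,e_i)+\tr\big((Y^{-1}Y')^2\big)~.
\]
By \eqref{e:discr} and \eqref{e:ZY},
\[
 2\beta\tau_iP_1(e_i,e_i)\leq\tau_i^2\big(1-Y(e_i,e_i)\big)+2\beta P_2(e_i,e_i)~.
\]
Adding up, we get $\sum\tau_i^2\leq\tr((Y^{-1}Y')^2)+2\beta\sum P_2(e_i,e_i)$. This says that the right-hand side of \eqref{e:second} is nonnegative.
\end{proof}

\section{Isodiametric problem for pairs of sets}\label{sec:pb}

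Given a nonempty compact set $F\subset X$, we set $F^*=\bigcap_{x\in F}\overline B(x,D)$. A pair $(F,F')$ of nonempty compact sets is \textit{admissible} if $F'\subset F^*$, a condition which is symmetric in $F$ and $F'$. We fix $\alpha\in(0,1)$. An admissible pair is \textit{extremal} if it maximizes $|F|^\alpha|F'|^{1-\alpha}$ among admissible pairs.

\begin{thm}\label{thm:existence}
Extremal pairs exist. For each extremal pair $(F,F')$ there is an extremal pair $(A,A')$ with $F\subset A$, $F'\subset A'$ and
\begin{equation}\label{e:dual}
 A'=A^*~,\qquad A=(A')^*~.
\end{equation}
\end{thm}

\begin{proof}
We argue as in \cite{lrv,bs}. The union of the two sets in an admissible pair has diameter at most $2D$. Up to isometries, a maximizing sequence therefore stays in a fixed ball, and a subsequence converges in the Hausdorff distance. The limit is admissible, and it is extremal by upper semicontinuity of the volume. For the second assertion take $A'=F^*$ and $A=F^{**}$, and note that $F^{***}=F^*$.
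\end{proof}

From now on $(A,A')$ is an extremal pair satisfying \eqref{e:dual}. Both sets have positive volume. We set
\[
 f(z)=\max_{y\in A'}d(z,y)~,\qquad r=D-\min f~,\qquad\kappa=\frac{\alpha\,|A'|}{(1-\alpha)\,|A|}~.
\]
The function $f$ is positive and $1$-Lipschitz. It is convex on a convex neighbourhood of the convex set $A=\{f\leq D\}$. Moving away from a farthest point of $A'$ increases $f$ at unit rate, so $\interior A=\{f<D\}$ and $\p A=\{f=D\}$. In particular, each point of $\p A$ is at distance $D$ from some point of $A'$; this is the counterpart of the necessary condition (NC) of \cite{lrv}. At such a point the upper density of $A$ is at most $1/2$. Hence $|\p A|=0$, $\interior A\neq\emptyset$ and $0<r<D$.

We shall use the following consequence of the convexity of $d(\cdot,y)$.
\begin{equation}\label{e:acute}
 \parbox{0.85\textwidth}{If $o\in\interior A$, $y\in A'$ and $d(x,y)=D$, then the directions from $x$ to $o$ and from $x$ to $y$ make an acute angle.}
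\end{equation}
All this remains true if one exchanges $A$ and $A'$, replacing $\alpha$ by $1-\alpha$ and $\kappa$ by $1/\kappa$.

The next two propositions are the weak form of the equation $J_{\p A}=\kappa$.

\begin{prop}\label{prop:inner}
Let $\Sigma\subset A$ be a smooth hypersurface with unit normal $\nu$. Let $x\in\Sigma$ be such that $y=\exp_x(-D\nu(x))\in A'$. Then $J_\Sigma(x)\geq\kappa$.
\end{prop}

\begin{proof}
Fix $o\in\interior A$. By \eqref{e:acute}, the geodesics from points of $\Sigma$ near $x$ to $o$ are transversal to $\Sigma$ and leave it on the side of $-\nu$. Apart from their initial points they lie in $\interior A$, by convexity of $f$. Hence, near $x$, the open side of $\Sigma$ opposite to $\nu$ lies in $\interior A$. Bending $\Sigma$ towards this side by a small multiple of $d(\cdot,x)^2$ changes $J_\Sigma(x)$ as little as we wish. We may thus assume that $\Sigma$ is a compact disk around $x$ and that $\Sigma\setminus\{x\}\subset\interior A$.

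Set $\phi(x',t)=\exp_{x'}(t\nu(x'))$. For small $\tau>0$, the map $\phi$ is an embedding on $\Sigma\times[0,\tau]$ and sends $\p\Sigma\times[0,\tau]$ into $\interior A$. Set
\[
 A^\tau=A\cup\phi(\Sigma\times[0,\tau])~,\qquad\Omega_\tau=\{(x',t)\in\Sigma\times[0,\tau]~;~\phi(x',t)\notin\interior A\}~.
\]
The sets $\Omega_\tau$ shrink to $(x,0)$ as $\tau\to0$. The gain of volume $m_\tau=|A^\tau|-|A|$ equals $|\phi(\Omega_\tau)|$. It is positive, since $\phi(x,t)$ is at distance $D+t$ from $y$ and so does not belong to $A$ for $t>0$.

Let $y'\in A'\setminus(A^\tau)^*$. The maximum of $d(y',\phi(\cdot,t))$ on $\Sigma$ is at most $D$ for $t=0$ and exceeds $D$ for some $t\leq\tau$. Hence it equals $D$ for some $t\in[0,\tau]$. Let $x'$ be a maximum point for this $t$. Then $(x',t)\in\Omega_\tau$, and in particular $x'\notin\p\Sigma$. The geodesic from $\phi(x',t)$ to $y'$ is therefore normal to $\phi(\Sigma\times\{t\})$, that is, $y'=\phi(x',t\pm D)$. For small $\tau$, the plus sign is excluded by \eqref{e:acute}.

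The Jacobian of $\phi$ has absolute value $1$ at $(x,0)$ and $J_\Sigma(x)$ at $(x,-D)$. The area formula then gives
\[
 |A'|-|(A^\tau)^*|\leq\big(J_\Sigma(x)+o(1)\big)\,m_\tau\qquad\text{as }\tau\to0~.
\]
Since $(A^\tau,(A^\tau)^*)$ is admissible, extremality yields $\alpha/|A|\leq(1-\alpha)J_\Sigma(x)/|A'|$.
\end{proof}

\begin{prop}\label{prop:outer}
Let $\Sigma$ be a smooth hypersurface through $x\in A$, with unit normal $\nu$ and with shape operator $>H_D$ at $x$. Assume that, near $x$, the set $A$ lies on the closed side of $\Sigma$ opposite to $\nu$. Then $J_\Sigma(x)\leq\kappa$.
\end{prop}

\begin{proof}
For $x'\in\Sigma$ set $y(x')=\exp_{x'}(-D\nu(x'))$. We first show that $y(x)\in A'$. Since $x\in\p A$, the set $W$ of unit vectors $\xi\in T_xX$ with $\exp_x(D\xi)\in A'$ is nonempty. It is compact and lies in an open half-space by \eqref{e:acute}. Hence the convex cone it generates is closed, and the vectors $e$ with $\scal{e}{\xi}>0$ for all $\xi\in W$ are dense in the dual cone. For such an $e$, the function $f$ decreases in the direction $e$, so $\exp_x(te)\in A$ for small $t>0$, and $\scal{e}{-\nu(x)}\geq0$. By duality, $-\nu(x)$ is a nonnegative combination of elements of $W$. Applying Lemma~\ref{lem:cone} to the balls centered in $A$, we get $y(x)\in A^*=A'$.

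By assumption, the restriction of $d(\cdot,y(x))$ to $\Sigma$ has a critical point with negative definite Hessian at $x$, and $d(\cdot,y(x))$ increases in the direction $\nu(x)$. These strict inequalities are stable. So there is an open neighbourhood $U$ of $x$ such that, for all $x'\in\Sigma$ close to $x$,
\begin{equation}\label{e:local}
 d(w,y(x'))<D\qquad\text{for all }w\in A\cap U,\ w\neq x'~.
\end{equation}

Suppose that some $w\in A\setminus\{x\}$ is at distance $D$ from $y(x)$. The directions from $y(x)$ to $x$ and to $w$ are not opposite, by \eqref{e:acute} with $A$ and $A'$ exchanged. Applying Lemma~\ref{lem:cone} at $y(x)$ to the balls centered in $A'$, we find an arc from $x$ to $w$ that lies in $(A')^*=A$ and on the sphere of radius $D$ around $y(x)$. This contradicts \eqref{e:local} with $x'=x$.

Thus $d(\cdot,y(x))<D$ on the compact set $A\setminus U$, and the same is true for $y(x')$ when $x'$ is close to $x$. Together with \eqref{e:local} this gives $y(x')\in A^*=A'$.

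The differential of $x'\mapsto y(x')$ at $x$ is invertible, because the shape operator of $\Sigma$ is $>H_D$. The points $y(x')$ thus form a smooth hypersurface $\Sigma'\subset A'$, which is normal to the same geodesics as $\Sigma$. With the normal pointing away from $\Sigma$, we have $J_{\Sigma'}(y(x))=1/J_\Sigma(x)$. Proposition~\ref{prop:inner} for the pair $(A',A)$ gives $1/J_\Sigma(x)\geq1/\kappa$.
\end{proof}

Proposition~\ref{prop:inner} translates into a differential inequality for $f$. We introduce the strictly decreasing function
\[
 \gamma(a)=\log\frac{\sigma(D-a)}{\kappa\,\sigma(a)}~,\qquad0<a<D~.
\]
By Alexandrov's theorem, in the Riemannian form due to Bangert~\cite{bangert}, a convex function has a second order Taylor expansion at almost every point.

\begin{lem}\label{lem:ae}
Let $z\in\interior A$ be a point where $f$ has a second order expansion, with gradient $\xi$ and Hessian $M$. Set $b=f(z)$ and $a=D-b$. Then $|\xi|=1$, $M\xi=0$, and the restriction $L$ of $M$ to $\xi^\perp$ satisfies
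\[
 L>H_b~,\qquad\Psi(L-H_b,H_a+H_b)\leq\gamma(a)~.
\]
As a consequence, $\gamma>0$ on $(0,r)$.
\end{lem}

\begin{proof}
Choose $y\in A'$ with $d(z,y)=b$. We have $f\geq d(\cdot,y)$ with equality at $z$. Hence $|\xi|=1$, $y=\exp_z(-b\xi)$ and $L\geq H_b$. Moreover $f(\exp_z(t\xi))=b+t$ for small $t>0$. Thus $\scal{M\xi}{\xi}=0$, and $M\xi=0$ because $M\geq0$.

Given $s>0$, the equation $\scal{\xi}{e}+\frac12\scal{(M+sI)e}{e}=0$ defines, in normal coordinates near $z$, a hypersurface on which $f\leq b$. Its shape operator at $z$ is $L+sI$. Its parallel hypersurface at distance $a$ lies in $A$. By Lemma~\ref{lem:parallel} and Proposition~\ref{prop:inner},
\[
 \sigma(b)\det(L+sI-H_b)\geq\kappa\,\sigma(a)\det(L+sI+H_a)~.
\]
Letting $s\to0$ gives the stated inequalities. Since $\Psi>0$, we get $\gamma(a)>0$ for a dense set of values $a\in(0,r)$, hence for all of them by monotonicity.
\end{proof}

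\section{Characterization of isodiametric sets}\label{sec:balls}

In this section we determine the extremal pairs. The isodiametric inequality and its consequences then follow quickly.

\begin{thm}\label{thm:pairs}
Every extremal pair consists of two concentric balls whose radii add up to $D$.
\end{thm}

\begin{proof}
A compact subset of full measure in a closed ball is the whole ball. By Theorem~\ref{thm:existence} it is thus enough to consider the pair $(A,A')$ of Section~\ref{sec:pb}.

For $t\in[0,r]$ set $A_t=\{f\leq D-t\}$, so that $N_t(A_t)\subset A$. The set of $t$ for which $N_t(A_t)=A$ is closed and contains $0$. Let $a_*$ be its maximum. By strict convexity of balls, $A_r$ is a single point $z_0$. If $a_*=r$, then $A=\overline B(z_0,r)$ and $A'=A^*=\overline B(z_0,D-r)$, as claimed.

We now assume $a_*<r$ and look for a contradiction. Fix $a_1\in(a_*,r)$ and set $\Lambda_0=4D/(r-a_1)$. The following lemma rounds off the edges of $A_a$ for $a>a_*$. The number $\theta$ measures the resulting gain in the equation, and $\delta$ measures how far one has to move in order to enclose $A$.

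\begin{lem}\label{lem:smooth}
Let $a\in(a_*,a_1]$, $b=D-a$ and $\eta=a-a_*$. There exist a compact convex set $E\subset A$ with smooth boundary, a point $z\in\p E$ with outer unit normal $\xi$ and shape operator $L$, and numbers $\delta>0$ and $\theta\in(0,\Lambda_0]$ such that the following properties hold.
\begin{itemize}
\item[(i)] $A\subset N_{a+\delta}(E)$ and $\exp_z((a+\delta)\xi)\in A$.
\item[(ii)] $\delta\leq2\eta\theta$.
\item[(iii)] $L>H_b+\frac{\omega\theta}{2}I$ and
\[
 \sigma(b)\det\big(L-H_b-\tfrac{\omega\theta}{2}I\big)\geq e^{-\delta}\kappa\,\sigma(a)\det(L+H_a)~.
\]
\end{itemize}
\end{lem}

\begin{proof}
Set $\delta_0=\max_{A_{a_*}}\dist(\cdot,A_a)-\eta$. We have $\delta_0>0$. Indeed, otherwise $A=N_{a_*}(A_{a_*})\subset N_a(A_a)$, against the maximality of $a_*$.

We shall choose first $\eps>0$ small and then $k>0$ large, both depending on $a$. Let $\chi$ be a smooth compactly supported probability density on the isometry group of $X$, such that $d(gw,w)\leq\eps$ for all $g$ in its support and all $w\in A$. Set
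\[
 u(w)=\int e^{kf(gw)}\chi(g)\,dg~,\qquad\tilde f=\frac1k\log u~,\qquad E=\{w\in A~;~\tilde f(w)\leq b\}~.
\]
The function $\tilde f$ is smooth, since the group acts transitively. On $A$ it is convex, by H\"older's inequality, and $|\tilde f-f|\leq\eps$. Hence $E$ is convex and $A_{a+\eps}\subset E\subset A_{a-\eps}\subset\interior A$. By convexity along geodesics ending at $z_0$, we have
\[
 |\nabla\tilde f|\geq\frac{r-a-\eps}{2D}\geq\frac1{\Lambda_0}\qquad\text{on }\p E~.
\]
In particular $\p E$ is smooth.

Define $\delta=\max_{A_{a_*}}\dist(\cdot,E)-\eta$. The sets $A_{a\pm\eps}$ converge to $A_a$ in the Hausdorff distance as $\eps\to0$, again by convexity of $f$. Hence $\delta\geq\delta_0/2$ for small $\eps$ and all $k$. Let $x_*\in A_{a_*}$ realize the maximum, and let $z\in\p E$ be its nearest point in $E$. Then $x_*=\exp_z((\eta+\delta)\xi)$, where $\xi$ is the outer unit normal at $z$. Property (i) follows from $A=N_{a_*}(A_{a_*})$.

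Write $\nabla\tilde f(z)=\xi/\Lambda$, so that $1\leq\Lambda\leq\Lambda_0$, and set $\theta=\Lambda-1$. By convexity,
\[
 b+\frac{\eta+\delta}{\Lambda}\leq\tilde f(x_*)\leq b+\eta+\eps~.
\]
Thus $\delta\leq\eta\theta+\Lambda_0\eps$, and (ii) holds as soon as $\Lambda_0\eps\leq\delta_0/4$. We note that
\begin{equation}\label{e:theta}
 \theta\geq\delta_0/(4\eta)~,
\end{equation}
a bound which does not depend on $\eps$ and $k$.

We turn to (iii). For almost every $g$, the function $f\circ g$ has a second order expansion at $z$. Let $\xi_g$ and $M_g$ be its gradient and Hessian there. Let $\mu$ be the probability measure $u(z)^{-1}e^{kf(gz)}\chi(g)\,dg$. Dominated convergence gives $\int\xi_g\,d\mu=\xi/\Lambda$. The second differences of the convex functions $e^{kf\circ g}$ along geodesics through $z$ are nonnegative, so Fatou's lemma gives
\[
 \frac{\Hess u(z)}{k\,u(z)}\geq\overline M:=\int\big(M_g+k\,\xi_g\otimes\xi_g\big)\,d\mu~.
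\]
In particular this integral converges. Since $|\nabla u(z)|=ku(z)/\Lambda$, we get
\begin{equation}\label{e:L}
 L\geq\Lambda\overline M\qquad\text{on }\xi^\perp~.
\end{equation}

Set $a^+=a+2\eps$ and $b^+=b+2\eps$. We have $|f(gz)-b|\leq2\eps$ on the support of $\chi$. By Lemma~\ref{lem:ae} at the point $gz$, and by the monotonicity of $H_t$, $\Psi$ and $\gamma$, we have on $\xi_g^\perp$
\[
 M_g>H_{b^+}(\xi_g)~,\qquad\Psi\big(M_g-H_{b^+}(\xi_g),\,H_{a^+}(\xi_g)+H_{b^+}(\xi_g)\big)\leq\gamma(a-2\eps)~.
\]
The vector $\xi_g$ is an eigenvector of $P(\xi_g)$, and it is an eigenvector of $M_g+k\,\xi_g\otimes\xi_g$ with eigenvalue $k$. For large $k$ this direction contributes $O(1/k)$ to $\Psi$, uniformly in $g$. Hence, for small $\eps$ and large $k$, almost all the pairs $(\xi_g,M_g+k\,\xi_g\otimes\xi_g)$ belong to the set described in Lemma~\ref{lem:convex} with parameters $a^+$, $b^+$ and $c=\gamma(a)+\delta_0/2$. So does their average $(\xi/\Lambda,\overline M)$.

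We restrict the forms to $\xi^\perp$, multiply them by $\Lambda$ and use \eqref{e:L}. This gives $L>\Lambda H_{b^+}(\xi/\Lambda)$ and
\begin{equation}\label{e:averaged}
 \det\big(L+\Lambda H_{a^+}(\xi/\Lambda)\big)\leq e^{\gamma(a)+\delta}\det\big(L-\Lambda H_{b^+}(\xi/\Lambda)\big)~.
\end{equation}
By \eqref{e:pq}, for $t\in(0,D]$,
\[
 \Lambda H_t(\xi/\Lambda)=\Lambda p(t)I+q(t)P(\xi)/\Lambda\geq H_t(\xi)+\omega\theta I~.
\]
In view of \eqref{e:theta}, for small $\eps$ we therefore have $\Lambda H_{a^+}(\xi/\Lambda)\geq H_a(\xi)$ and $\Lambda H_{b^+}(\xi/\Lambda)\geq H_b(\xi)+\frac{\omega\theta}2I$. Now (iii) follows from \eqref{e:averaged}.
\end{proof}

We resume the proof of Theorem~\ref{thm:pairs}. We apply Lemma~\ref{lem:smooth} with $a$ close to $a_*$, and denote by $C$ various constants that do not depend on $a$. By (ii), we have $\delta\leq2\Lambda_0\eta$. For small $\eta$ it follows that $b-\delta\geq(D-a_1)/2$ and
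\begin{equation}\label{e:shift}
 H_{b-\delta}\leq H_b+C\delta I\leq H_b+\tfrac{\omega\theta}4I~.
\end{equation}
By (iii), the operator $T=(L-H_{b-\delta})^{-1}$ is well defined and positive.

Since $E$ is convex and $a+\delta<D$, the point $x=\exp_z((a+\delta)\xi)$ has $z$ as its unique nearest point in $E$. Near $x$, the set $N_{a+\delta}(E)$ is therefore bounded by the parallel hypersurface of $\p E$ at distance $a+\delta$. By (i) and Lemma~\ref{lem:parallel}, Proposition~\ref{prop:outer} applies to this hypersurface. Setting $\Theta(t)=\sigma(t)\det(L+H_t)$, we get
\begin{equation}\label{e:super}
 \sigma(b-\delta)\det T^{-1}\leq\kappa\,\Theta(a+\delta)~.
\end{equation}
On the other hand, (iii) and \eqref{e:shift} give
\[
 e^{-\delta}\kappa\,\Theta(a)\leq\sigma(b)\det\big(T^{-1}-\tfrac{\omega\theta}4I\big)\leq\sigma(b)\det T^{-1}\,\exp\big(-\tfrac{\omega\theta}4\tr T\big)~.
\]
Combining the two inequalities,
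\[
 \frac{\omega\theta}4\tr T\leq C\delta+\log\frac{\Theta(a+\delta)}{\Theta(a)}~.
\]
We have $\Theta(t)=\det S_t'\,\det L\,\det(L^{-1}+H_t^{-1})$. The derivatives of $\log\det S_t'$ and of $H_t^{-1}$ are bounded on $(0,D]$, and $H_t\leq(C/t)I$. It follows that $|(\log\Theta)'|\leq C(1+\min(\|L\|,1/a))$ on $[a,a+\delta]$. Using (ii) and dividing by $\theta$, we obtain
\begin{equation}\label{e:key}
 \tr T\leq C\eta\,\big(1+\min(\|L\|,1/a)\big)~.
\end{equation}
Finally, with $G=H_{a+\delta}+H_{b-\delta}$, we can rewrite \eqref{e:super} as
\begin{equation}\label{e:super2}
 \sigma(b-\delta)\leq\kappa\det\big(S_{a+\delta}(I+GT)\big)~.
\end{equation}

We now let $a\downarrow a_*$, so that $\eta\to0$ and $\delta\to0$.

If $a_*>0$, then $T\to0$ by \eqref{e:key}, while $G$ stays bounded. Hence \eqref{e:super2} gives $\sigma(D-a_*)\leq\kappa\,\sigma(a_*)$, that is, $\gamma(a_*)\leq0$. This contradicts Lemma~\ref{lem:ae}.

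If $a_*=0$, then $\eta=a$ and $T$ stays bounded by \eqref{e:key}. We have $S_{a+\delta}\to0$ and $S_{a+\delta}G-I\to0$. Hence \eqref{e:super2} gives $\liminf\det T\geq\sigma(D)/\kappa>0$. It follows that $T^{-1}$ stays bounded, and so does $L$. But then $T\to0$ by \eqref{e:key}, which is again a contradiction.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $X$ be one of the spaces of Section~\ref{sec:prelim}, and let $0<D<D_0$, where $D_0=+\infty$ in the hyperbolic case and $D_0=\arctan(1/\sqrt2)$ in the projective case.
\begin{itemize}
\item[(i)] Let $F$, $F'\subset X$ be nonempty compact sets with $d(x,y)\leq D$ for all $x\in F$ and $y\in F'$. Then $\rho(F)+\rho(F')\leq D$. If both sets have positive volume and equality holds, they are concentric balls.
\item[(ii)] Every measurable set $F\subset X$ with $\diam F\leq D$ satisfies $|F|\leq v(D/2)$. Equality holds if and only if $F$ is a subset of full measure of a closed ball of radius $D/2$.
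\end{itemize}
\end{thm}

\begin{proof}
Each of the sets in (i) lies in a ball of radius $D$, so the inequality is clear if one of them has volume zero. Assume that both have positive volume and that $\rho(F)+\rho(F')\geq D$. Choose $t_0\in(0,D)$ with $t_0\leq\rho(F)$ and $D-t_0\leq\rho(F')$. Then choose $\alpha\in(0,1)$ so that $t_0$ is a critical point of the concave function
\[
 t\mapsto\alpha\log v(t)+(1-\alpha)\log v(D-t)~.
\]
By Theorem~\ref{thm:pairs}, the maximal value among admissible pairs is $v(t_0)^\alpha v(D-t_0)^{1-\alpha}$. This is at most $|F|^\alpha|F'|^{1-\alpha}$. Hence $(F,F')$ is extremal, and consists of concentric balls with $\rho(F)+\rho(F')=D$. This proves (i). Statement (ii) follows by applying (i) to the pair $(\overline F,\overline F)$.
\end{proof}

We conclude with two consequences.

\begin{cor}\label{cor:products}
Let $X_1\times\dots\times X_l$ be a Riemannian product in which each factor is $\R$ or a rank one symmetric space of noncompact type, with any normalization. Then no set of diameter $D$ has larger volume than a ball of radius $D/2$.
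\end{cor}

\begin{proof}
Inequality \eqref{e:main} is invariant under scaling and is elementary in $\R$, so it holds in each factor. Fix a point $o=(o_1,\dots,o_l)$ and a compact set $F$ of diameter $D$. Replace each nonempty slice of $F$ parallel to $X_1$ by the closed ball centered at $o_1$ with the same volume. The new set is compact, by upper semicontinuity of the volume of the slices, and it has the same volume as $F$. By \eqref{e:main}, the largest distance between any two slices does not increase, hence neither does the diameter.

We repeat this for each factor in turn. Each step preserves the symmetries obtained before. The final set is invariant under the geodesic symmetry at $o$ and has diameter at most $D$. It is therefore contained in $\overline B(o,D/2)$.
\end{proof}

Let $\C^n\times\R$ be the Heisenberg group, with the law $[z,t]\cdot[z',t']=[z+z',t+t'+2\operatorname{Im}z\cdot\overline{z'}]$, the Lebesgue measure, and the Kor\'anyi gauge $\|[z,t]\|=(|z|^4+t^2)^{1/4}$. Its homogeneous dimension is $Q=2n+2$. A conformal factor $\lambda$ changes the Kor\'anyi distance into $d_\lambda(x,y)=\sqrt{\lambda(x)\lambda(y)}\,\|x^{-1}\cdot y\|$, and the measure into $\lambda^Q\,dx$.

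\begin{cor}\label{cor:heis}
For every measurable function $\lambda:\C^n\times\R\to[0,+\infty)$,
\[
 \int\lambda^Q\,dx\leq\frac{\pi^{n+1}}{4^n\,n!}\,\Big(\sup_{x,y}d_\lambda(x,y)\Big)^Q~.
\]
Equality holds for $\lambda_0([z,t])=((1+|z|^2)^2+t^2)^{-1/2}$.
\end{cor}

\begin{proof}
By homogeneity we may assume $d_\lambda\leq1$. The Cayley transform onto the unit sphere of $\C^{n+1}$ has Jacobian $2^{2n+1}\lambda_0^Q$. If it sends $x$, $y$ to $\xi$, $\zeta$, then $d_{\lambda_0}(x,y)^2=\frac12|1-\xi\cdot\overline\zeta|$. See \cite[Appendix A]{fl} for both formulas. The sphere has area $2\pi^{n+1}/n!$, so equality holds for $\lambda_0$.

Regard $h=\lambda/\lambda_0$ as a function on the sphere. It satisfies $h(\xi)h(\zeta)|1-\xi\cdot\overline\zeta|\leq2$, and we have to show that the mean value $m$ of $h^Q$ is at most $1$. By Lusin's theorem, we may assume that $h$ is continuous and positive on a compact set $W$ and vanishes elsewhere.

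Identify the sphere with the unit tangent sphere at a point $o\in\C H^{n+1}$, and set
\[
 F_R=\{\exp_o(t\xi)~;~\xi\in W,\ R/2\leq t\leq R+\log h(\xi)\}~.
\]
Here $v(t)$ is a constant multiple of $\sinh^Qt$, so $|F_R|=(m+o(1))\,v(R)$ as $R\to\infty$. By \eqref{e:cos}, the distance $d$ between two points $\exp_o(t\xi)$ and $\exp_o(s\zeta)$ of $F_R$ satisfies, uniformly,
\[
 \cosh d=\tfrac14\,e^{t+s}\big(|1-\xi\cdot\overline\zeta|+o(1)\big)\leq\tfrac12\,e^{2R}\,(1+o(1))~.
\]
Hence $\diam F_R\leq2R+o(1)$. Theorem~\ref{thm:main} gives $|F_R|\leq(1+o(1))\,v(R)$, and so $m\leq1$.
\end{proof}

\end{document}
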